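\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\p}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathcal C}
\newcommand{\pth}{\mathcal P}
\newcommand{\bpi}{\bar\pi}

\begin{document}
\title{The limit profile of the Aldous chain on cladograms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We find the total variation limit profile of the Aldous chain on cladograms, and show that it is unchanged when the leaf labels are erased, as F\'eray and Teyssier conjectured. In particular the $\epsilon$-mixing time is asymptotic to $c(\epsilon)n^2$, and there is no cutoff. The same holds for Ford's $\alpha$-chains. The key step is a non-Markovian coupling which shows that the labels mix in $O(n\log n)$ steps.
\end{abstract}

\section{Introduction}

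How long must one keep moving the leaves of a tree before the tree is random? The question comes from phylogenetics, where Markov chains are used to sample evolutionary trees. It is also a close relative of card shuffling, with the extra feature that the object carrying the labels changes as the labels move.

For a signed measure $\nu$ on a finite set, let $\|\nu\|=\frac12\sum_y|\nu(y)|$. If a Markov chain has transition matrix $P$ and stationary distribution $\pi$, put
\[
d(t)=\max_x\|P^t(x,\cdot)-\pi\|,\qquad T_{\rm mix}(\epsilon)=\min\{t:d(t)\le\epsilon\}.
\]
The \emph{limit profile} of a sequence of chains is the limit of $d$ after time has been rescaled.

A \emph{cladogram} is an unrooted tree with at least three leaves, whose leaves have distinct labels and whose other vertices have degree three. Let $\C_n$ be the set of cladograms with labels $1,\dots,n$. One step of the \emph{Aldous chain} on $\C_n$ deletes a uniformly chosen leaf, suppresses the resulting vertex of degree two, and reattaches the leaf to the middle of a uniformly chosen edge. More generally, fix $\alpha\in[0,1)$, and give weight $1-\alpha$ to the edges that end in a leaf and weight $\alpha$ to the others, as in Ford's model \cite{Fo}. In the \emph{$\alpha$-chain} (see \cite{NW}) the edge is chosen with probability proportional to its weight. The Aldous chain is the case $\alpha=\frac12$.

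Aldous \cite{A} bounded the mixing time of his chain between the orders $n^2$ and $n^3$, and conjectured that the first is correct. Schweinsberg \cite{S} showed that the relaxation time has order $n^2$, and diffusion limits were constructed in \cite{LMW,FPRW}. Recently F\'eray and Teyssier \cite{FT} proved Aldous's conjecture. Their coupling gives the mixing time up to a constant factor, and in \cite[Section 1.4]{FT} they raise the problem of the limit profile. They point out that the unlabelled chain should be accessible by the algebraic methods of Fulman \cite{Fu} and of F\'eray and Rivera-Lopez \cite{FR}. From an analogy with the random-to-random shuffle they predict that the labels mix much sooner than the shape, so that the two chains have the same profile. They leave this step open.

In this paper we prove the prediction and find the profile, for every $\alpha\in[0,1)$. For $\alpha\ne\frac12$ we know of no earlier determination even of the order of the mixing time. To pass from shapes to labelled trees we use the idea that Morris and Qin \cite{MQ} introduced for the random-to-random shuffle: two labels are interchanged in all moves before a last good time, and the resulting bound is combined with path coupling \cite{BD}.

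\section{Main results}

Throughout, $\alpha\in[0,1)$ is fixed, $n\ge20$, and $P$ is the transition matrix of the $\alpha$-chain on $\C_n$. We write $d_n$ and $T^{(n)}_{\rm mix}$ to show the dependence on $n$.

The \emph{shape} $\bar x$ of a cladogram $x$ is the tree with its labels erased. Let $D$ be the Markov kernel on shapes that deletes a uniform leaf, and let $U$ be the kernel that attaches a new leaf to an edge chosen according to weight. Kernels are composed from left to right. The shape of the $\alpha$-chain is a Markov chain with transition matrix $\bar P=DU$, and we write $\bar d_n$ for its distance to stationarity. Let $S_3,S_4,\dots$ be the shapes obtained by applying $U$ repeatedly to the tree with three leaves, and let $\bpi_m$ be the law of $S_m$. It gives positive mass to every shape with $m$ leaves. The stationary distribution $\pi_n$ of $P$ is the law of $S_n$ with uniformly random labels. For $\alpha=\frac12$ it is uniform on $\C_n$, which has $(2n-5)!!$ elements.

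Let $x[k]=\bar xD^{n-k}$ be the law of the shape spanned by $k$ random leaves of $x$. For cladograms $x_n$ whose sizes tend to infinity, write $x_n\to\xi=(\xi[k])_{k\ge5}$ if $x_n[k]\to\xi[k]$ for every $k$. The set $\Xi$ of all such limits is compact in the product topology.

There is only one shape with $k$ leaves when $k\le5$. With six leaves there are two: the \emph{comb}, whose internal vertices form a path, and the \emph{snowflake}, in which three pairs of leaves surround a central vertex. Let $\gamma\in\Xi$ be the limit of large combs. Let $s(x)$ be the mass that $x[6]$ gives to the snowflake, and define $s(\xi)$ likewise. The mass of the snowflake under $\bpi_6$ is $s_*=(1-\alpha)/(5-3\alpha)$.

The profile is built from two random objects. The first is $Z=(Z[k])_{k\ge5}$, where
\begin{equation}\label{defZ}
Z[k](\tau)=\lim_{m\to\infty}\p(S_k=\tau\mid S_m).
\end{equation}
By the Markov property this is the limit of a reverse martingale, so it exists almost surely and in $L^1$, and $\E Z[k]=\bpi_k$. When $\alpha=\frac12$, numbering the leaves in order of arrival gives a uniform cladogram, and hence $\p(S_k=\cdot\mid S_m)=S_m[k]$. In that case $Z[k]$ is the conditional law, given a Brownian continuum random tree \cite{A3}, of the shape spanned by $k$ points sampled from its mass measure. (This interpretation is not used in the proofs.)

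The second object is a pure death process started from infinity. Let $r_k=k(k-1-3\alpha)$, let $E_6,E_7,\dots$ be independent exponential variables of mean one, and for $c>0$ put
\[
K_c=\min\Big\{k\ge5:\sum_{j>k}E_j/r_j\le c\Big\},\qquad q_k(c)=\p(K_c=k).
\]
With $\tau$ running over the shapes with $k$ leaves, define
\[
h_c(\xi,\eta)=\sum_{k\ge5}q_k(c)\sum_\tau\frac{\xi[k](\tau)\,\eta[k](\tau)}{\bpi_k(\tau)},\qquad
\Phi_\xi(c)=\tfrac12\E\big|h_c(\xi,Z)-1\big|,\qquad
\Phi(c)=\max_{\xi\in\Xi}\Phi_\xi(c).
\]
Here is our main result.

\begin{theorem}\label{main}
Let $c>0$ and $t=\lfloor cn^2\rfloor$.
\begin{enumerate}
\item[(a)] If $x_n\in\C_n$ and $x_n\to\xi$, then $\|P^t(x_n,\cdot)-\pi_n\|$ and $\|\bar P^t(\bar x_n,\cdot)-\bpi_n\|$ both tend to $\Phi_\xi(c)$.
\item[(b)] Both $d_n(t)$ and $\bar d_n(t)$ tend to $\Phi(c)$.
\item[(c)] The function $\Phi$ is continuous and strictly decreasing, and maps $(0,\infty)$ onto $(0,1)$. Hence $T^{(n)}_{\rm mix}(\epsilon)\sim\Phi^{-1}(\epsilon)\,n^2$ for every $\epsilon\in(0,1)$, and there is no cutoff.
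\end{enumerate}
\end{theorem}

The next theorem describes the late stages of the convergence.

\begin{theorem}\label{late}
\begin{enumerate}
\item[(a)] For $n\ge61$, the largest modulus of an eigenvalue of $P$ other than $1$ is $1-r_6/r_n$. In particular, the relaxation time of the Aldous chain is exactly $n(2n-5)/42$.
\item[(b)] Suppose $\alpha\le\frac12$. Then $\Phi(c)=\Phi_\gamma(c)$ for all sufficiently large $c$, and $\Phi(c)\sim A\kappa e^{-r_6c}$ as $c\to\infty$, where
\[
A=\prod_{j\ge7}\frac{r_j}{r_j-r_6},\qquad \kappa=\frac{\E|s(Z)-s_*|}{2(1-s_*)}>0.
\]
\end{enumerate}
\end{theorem}

For the Aldous chain, $r_6=21$, $s_*=1/7$ and $A=138567/1024$. The spectrum of its unlabelled version is given in \cite{FR}; the point of (a) is that the labels contribute nothing slower. We do not determine whether the comb attains the maximum in $\Phi(c)$ for every $c$.

For the Aldous chain we can also follow the individual transition probabilities.

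\begin{theorem}\label{local}
Let $\alpha=\frac12$ and $c>0$. If $x_n,y_n\in\C_n$ satisfy $x_n\to\xi$ and $y_n\to\eta$, then
\[
P^{\lfloor cn^2\rfloor}(x_n,y_n)/\pi_n(y_n)\to h_c(\xi,\eta).
\]
Consequently the separation distance has limit profile $1-\min_{\Xi\times\Xi}h_c$, and the $l^\infty$ distance has limit profile $\max_{\Xi\times\Xi}|h_c-1|$.
\end{theorem}

For a permutation $\sigma$, let $\sigma x$ be the result of applying $\sigma$ to the labels of $x$. All three theorems rest on the following lemma.

\begin{lemma}\label{labels}
For every $x\in\C_n$, every transposition $(i,j)$ and every $t\ge0$,
\[
\|P^t(x,\cdot)-P^t((i,j)x,\cdot)\|\le2\Big(1-\frac1{2n}\Big)^t.
\]
\end{lemma}

We also need a description of the shape. Let $N_t$ be the Markov chain on $\{5,\dots,n\}$ with $N_0=n$ that moves from $k\ge6$ to $k-1$ with probability $r_k/r_n$, and otherwise stays where it is.

\begin{lemma}\label{shapes}
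\begin{enumerate}
\item[(a)] We have $\bpi_n\bar P=\bpi_n$ and $\bar P^t(\bar x,\cdot)=\sum_{k=5}^n\p(N_t=k)\,x[k]U^{n-k}$.
\item[(b)] The function $s-s_*$ is an eigenfunction of $P$ with eigenvalue $1-r_6/r_n$.
\item[(c)] For $c>0$, the variable $N_{\lfloor cn^2\rfloor}$ converges in law to $K_c$, and for large $n$ it is stochastically smaller than $K_{c/2}$. Moreover $\p(K_c\ge k)\le\exp(-cr_k/2+Ck)$ for $k\ge6$, where $C$ is a constant.
\end{enumerate}
\end{lemma}

These two lemmas are proved in Sections \ref{seclabels} and \ref{secshapes}. Theorems \ref{late} and \ref{local} are proved in Section \ref{secrest}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Pi$ be the kernel that permutes the labels uniformly at random. It commutes with $P$, so $P^t\Pi(x,\cdot)$ is the average of $P^t(\sigma x,\cdot)$ over all $\sigma$. One can get from $x$ to $\sigma x$ with fewer than $n$ transpositions. Adding up the bounds of Lemma \ref{labels} along the way gives
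\begin{equation}\label{sym}
\|P^t(x,\cdot)-P^t\Pi(x,\cdot)\|\le2n\Big(1-\frac1{2n}\Big)^t.
\end{equation}
The measures $P^t\Pi(x,\cdot)$ and $\pi_n$ are invariant under relabelling, so their distance is the same as that of the corresponding laws on shapes. Since erasing labels cannot increase a distance,
\begin{equation}\label{compare}
0\le\|P^t(x,\cdot)-\pi_n\|-\|\bar P^t(\bar x,\cdot)-\bpi_n\|\le2n\Big(1-\frac1{2n}\Big)^t.
\end{equation}
It is therefore enough to prove (a) and (b) for $\bar P$.

(a) By Bayes' rule, the density of $x_n[k]U^{n-k}$ with respect to $\bpi_n$, evaluated at $S_n$, is
\[
W_{n,k}=\sum_\tau\frac{x_n[k](\tau)\,\p(S_k=\tau\mid S_n)}{\bpi_k(\tau)}.
\]
Lemma \ref{shapes}(a) now gives
\[
\|\bar P^t(\bar x_n,\cdot)-\bpi_n\|=\tfrac12\E\Big|\sum_k\p(N_t=k)W_{n,k}-1\Big|.
\]
For a signed measure $\nu$ on shapes with $k$ leaves, put $L_k\nu=\sum_\tau\nu(\tau)Z[k](\tau)/\bpi_k(\tau)$. Then
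\begin{equation}\label{L}
L_k\bpi_k=1,\qquad \tfrac12\E|L_k\nu|\le\|\nu\|,\qquad h_c(\xi,Z)=\sum_kq_k(c)L_k\xi[k].
\end{equation}
Each $W_{n,k}$ is nonnegative with mean one, and by (\ref{defZ}) it tends to $L_k\xi[k]$ in $L^1$ when $k$ is fixed. By Lemma \ref{shapes}(c), $\sum_k|\p(N_t=k)-q_k(c)|\to0$. This proves (a). The same argument applies when $n$ runs along a subsequence.

(b) By (\ref{L}),
\[
|\Phi_\xi(c)-\Phi_\eta(c')|\le\sum_kq_k(c)\|\xi[k]-\eta[k]\|+\tfrac12\sum_k|q_k(c)-q_k(c')|.
\]
Each $q_k$ is continuous, so $\Phi_\xi(c)$ is jointly continuous in $\xi$ and $c$. Hence the maximum defining $\Phi$ is attained, and $\Phi$ is continuous. Every sequence of starting states has a convergent subsequence, so (a) gives $\limsup\bar d_n(t)\le\Phi(c)$.

For the reverse inequality we check that each $\xi\in\Xi$ is a limit along the full sequence of sizes. Given $n$, choose a cladogram $y$ with at least $n$ leaves such that $\|y[k]-\xi[k]\|\le1/n$ for $5\le k\le n$. Let $x_n$ be spanned by $n$ random leaves of $y$, renumbered from $1$ to $n$. Then $x_n[k](\tau)$ has mean $y[k](\tau)$. Its variance is at most $2k^2/n$. Indeed, two independent $k$-sets of leaves, whether drawn from $x_n$ or from $y$, are disjoint except with probability at most $k^2/n$, and given disjointness they have the same law in the two cases. Thus $x_n\to\xi$ in probability, and suitable realizations form a sequence converging to $\xi$. Now (a) gives $\liminf\bar d_n(t)\ge\Phi(c)$.

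(c) The function $s$ takes values in $[0,1]$ and vanishes on combs. By Lemma \ref{shapes}(b), its mean under $\pi_n$ is $s_*$, while for the chain $X_t$ started from a comb
\begin{equation}\label{mean}
\E s(X_t)=s_*-s_*(1-r_6/r_n)^t.
\end{equation}
It follows that
\begin{equation}\label{lower}
\Phi(c)\ge\Phi_\gamma(c)\ge s_*e^{-r_6c}>0.
\end{equation}
Since $x[5]U^{n-5}=\bpi_n$, every row of $\bar P^u$ is at least $\p(N_u=5)\bpi_n$. Therefore $\bar d_n(t+u)\le\p(N_u>5)\,\bar d_n(t)$, and in the limit
\[
\Phi(c+c')\le(1-q_5(c'))\,\Phi(c).
\]
We have $q_5(c')>0$ for all $c'>0$, and $q_5(c')\to1$ as $c'\to\infty$. So $\Phi$ decreases strictly to zero.

It remains to show that $\Phi(c)\to1$ as $c\to0$. In the growth process $S_m$, follow the three branches at the central vertex of $S_3$. A branch with $l$ leaves has total weight $l-\alpha$, so the branch sizes form a P\'olya urn. Their proportions converge to a Dirichlet$(1-\alpha,1-\alpha,1-\alpha)$ vector $(V_1,V_2,V_3)$. Two leaves from each branch span a snowflake, so almost surely
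\[
\liminf_m s(S_m)\ge V:=90(V_1V_2V_3)^2>0.
\]
On the other hand, (\ref{mean}) gives $\E s(X_t)\le r_6t/r_n$. Comparing the two probabilities of the event $\{s<\delta\}$, we obtain $\Phi(c)\ge1-r_6c/\delta-\p(V\le\delta)$. Let $c\to0$ and then $\delta\to0$. The assertion about $T^{(n)}_{\rm mix}$ follows because $d_n$ is nonincreasing.
\end{proof}

\section{Proof of Lemma \ref{labels}}\label{seclabels}

Write $w(e)$ for the weight of an edge $e$, and $y-m$ for the cladogram $y$ with leaf $m$ deleted. The total weight of a cladogram with $k$ leaves is
\[
w_k=k(1-\alpha)+(k-3)\alpha=k-3\alpha .
\]
Suppose that $y$ has at least four leaves. Call the three edges that meet at the neighbour of $m$ the \emph{fork} of $m$. Deleting $m$ replaces its fork by a single edge $e_m$ of $y-m$, and does not change the other edges or their weights. The fork consists of an edge of weight $w(e_m)$, an edge of weight $\alpha$, and the edge leading to $m$. Hence
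\begin{equation}\label{fork}
\text{the fork of $m$ has total weight }w(e_m)+1.
\end{equation}

Let $y$ have $n-1$ leaves, one of which, $m$, is marked. We define two ways of attaching a new leaf $a$ to $y$.
\begin{itemize}
\item \emph{Exceptional insertion.} Attach $a$ to an edge of the fork of $m$, chosen according to weight.
\item \emph{Ordinary insertion.} Choose an edge $f$ of $y-m$ according to weight. If $f\ne e_m$, attach $a$ to $f$. If $f=e_m$, attach $a$ to an edge of the fork of $m$, chosen according to weight.
\end{itemize}
Put $\rho=1/w_{n-1}$, so that $1-\rho=w_{n-2}/w_{n-1}$. By (\ref{fork}), an insertion that is exceptional with probability $\rho$ and ordinary otherwise selects each edge $e$ of $y$ with probability $w(e)/w_{n-1}$, whichever leaf is marked. Furthermore, if $z$ is the result of an ordinary insertion, then
\begin{equation}\label{blind}
z-m\text{ is obtained from }y-m\text{ by attaching $a$ to $f$.}
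\end{equation}
Thus the effect of an ordinary insertion on the unmarked leaves does not depend on where the marked leaf is.

\subsection{The coupling}

Fix $x$, distinct labels $i$ and $j$, and a time $t$. A \emph{move} is a label together with a type, ordinary or exceptional. A \emph{path} is a sequence $\pth$ of $t$ moves, and $a_u$ denotes the label of its $u$th move. In a \emph{random path} all labels and types are independent, the labels are uniform, and each move is exceptional with probability $\rho$.

Call $u$ an \emph{$ij$-time} if $a_u\in\{i,j\}$. If there is an $ij$-time $v\le u$, take the latest one, and let the marked leaf at time $u$ be the element of $\{i,j\}$ other than $a_v$. Note that the marked leaf is never $a_u$.

A path drives a process on $\C_n$ as follows. At time $u$, delete $a_u$ and reattach it by an insertion of the prescribed type, choosing edges with fresh randomness. Before the first $ij$-time no leaf is marked, and we ignore the type and choose an edge according to weight. The type of the $u$th move is independent of $a_u$ and of the past. Hence the process driven by a random path is the $\alpha$-chain.

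Say that an $ij$-time $u$ is \emph{good} if there is a next $ij$-time $u'\le t$, and
\begin{enumerate}
\item $a_{u'}\ne a_u$;
\item the moves at times $u,u+1,\dots,u'-1$ are all ordinary.
\end{enumerate}
If $\pth$ has a good time, let $T$ be the last one, and form $\theta\pth$ by interchanging the labels $i$ and $j$ in the moves at times $1,\dots,T-1$. Otherwise put $T=\infty$ and $\theta\pth=\pth$. This is the map of \cite{MQ}. The notion of a good time there involves a queue of misplaced cards, whose role is played here by condition 2.

Whether $u$ is good depends only on the moves from time $u$ onwards. So $\theta\pth$ has the same last good time as $\pth$, and $\theta$ is an involution. It also leaves the types unchanged, and therefore it preserves the law of a random path.

\begin{lemma}\label{meet}
Let $\pth$ be a path with $T<\infty$. Let $X$ be the process driven by $\pth$ from $x$, and let $X'$ be the process driven by $\theta\pth$ from $(i,j)x$. Then $X$ and $X'$ can be coupled so that $X_t=X'_t$.
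\end{lemma}

\begin{proof}
Before time $T$, the moved and marked leaves of $X'$ are the images under $(i,j)$ of those of $X$. By choosing corresponding edges we arrange that $X'_u=(i,j)X_u$ for all $u<T$. In particular,
\begin{equation}\label{start}
X_{T-1}-i-j=X'_{T-1}-i-j.
\end{equation}
From time $T$ on, the two processes have the same moves and the same marked leaf. Let $T'$ be the next $ij$-time after $T$. By symmetry we may assume that $a_T=i$ and $a_{T'}=j$. At each time $u$ with $T\le u<T'$ the marked leaf is then $j$, and the move is ordinary. We show by induction that we can keep
\begin{equation}\label{inv}
X_u-j=X'_u-j\qquad(T\le u<T').
\end{equation}
The trees $X_{u-1}-a_u-j$ and $X'_{u-1}-a_u-j$ are equal, by (\ref{start}) when $u=T$ and by the induction hypothesis when $u>T$. So we may use the same edge $f$ of this tree in both ordinary insertions, and (\ref{blind}) gives (\ref{inv}).

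At time $T'$ both processes delete $j$, which leaves identical trees. From then on we make the same choices in both.
\end{proof}

\begin{lemma}\label{tail}
For a random path, $\p(T=\infty)\le\frac75\big(1-\frac1{2n}\big)^t$.
\end{lemma}

\begin{proof}
Let $Y_u=0$ if the first $u$ moves already contain a good time together with its next $ij$-time. If they do not, let $Y_u=1$ when there has been an $ij$-time and all moves from the latest one through time $u$ are ordinary, and let $Y_u=2$ otherwise. Then $Y_0=2$, and $T=\infty$ if and only if $Y_t\ne0$. The process $Y$ is a Markov chain, absorbed at $0$. Its only changes of state, with their probabilities, are
\[
1\to0:\ \frac1n,\qquad 1\to2:\ \Big(1-\frac1n\Big)\rho,\qquad 2\to1:\ \frac2n(1-\rho).
\]
Let $g(0)=0$, $g(1)=1$ and $g(2)=\frac75$. Since $n\ge20$, we have $\rho\le\frac1{n-4}\le\frac5{4n}\le\frac18$. Hence
\begin{align*}
\E(g(Y_{u+1})\mid Y_u=1)&=\Big(1-\frac1n\Big)\Big(1+\frac{2\rho}5\Big)\le\Big(1-\frac1{2n}\Big)g(1),\\
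\E(g(Y_{u+1})\mid Y_u=2)&=\frac75\Big(1-\frac{4(1-\rho)}{7n}\Big)\le\Big(1-\frac1{2n}\Big)g(2).
\end{align*}
It follows that $\p(Y_t\ne0)\le\E g(Y_t)\le\frac75(1-\frac1{2n})^t$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{labels}]
Draw a random path $\pth$, and then run $X$ and $X'$, coupled as in Lemma \ref{meet} if $T<\infty$ and independently otherwise. Both $\pth$ and $\theta\pth$ are random paths, so $X_t$ and $X'_t$ have laws $P^t(x,\cdot)$ and $P^t((i,j)x,\cdot)$. The distance between these laws is at most $\p(X_t\ne X'_t)\le\p(T=\infty)$, and Lemma \ref{tail} applies.
\end{proof}

\noindent\textbf{Remark.} By (\ref{sym}) the labels are mixed after $O(n\log n)$ steps, and this order is sharp. Call two leaves with a common neighbour a \emph{cherry}, and start from a tree with $\lfloor n/2\rfloor$ cherries. A given cherry escapes both deletion and insertion on its two edges for $t$ steps with probability $(1-2/n)^t(1-2(1-\alpha)\rho)^t$. For two cherries each $2$ becomes a $4$, so these events are negatively correlated. By Chebyshev's inequality, the number of original cherries present at time $\lfloor\frac15n\log n\rfloor$ tends to infinity in probability. After a uniform relabelling, its mean is at most one. So the left side of (\ref{sym}) tends to one at that time.

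\section{Proof of Lemma \ref{shapes}}\label{secshapes}

We start from a commutation relation of the kind studied in \cite{Fu,FR}. For $\alpha=\frac12$, relation (\ref{comm}) below is in \cite[Section 5.6]{FR}. The expansion that we derive from it is an analogue of the lines-of-descent expansions of population genetics (see \cite{T}).

We work with formal linear combinations of cladograms. Let $R_az=z-a$. For a label $b$ not in $z$, let $I_bz$ be the sum, over the edges $e$ of $z$, of $w(e)$ times the tree obtained by attaching $b$ to $e$. Let $z^{a\to b}$ be $z$ with $a$ renamed $b$. Attaching $b$ anywhere in the fork of $a$ and then deleting $a$ produces $z^{a\to b}$, and so does attaching $b$ to the edge $e_a$ of $z-a$. By (\ref{fork}), if $z$ has at least four leaves then
\begin{equation}\label{labcomm}
R_aI_bz=I_bR_az+z^{a\to b}.
\end{equation}

(a) Let $z$ have $m\ge4$ leaves. Attach a leaf $b$ according to weight, and then delete one of the $m+1$ leaves at random. Deleting $b$ returns $z$. If another leaf $a$ is deleted, the outcome is given by (\ref{labcomm}) divided by $w_m$. Here $I_bR_az$ has total mass $w_{m-1}$, and $z^{a\to b}$ has the same shape as $z$. Since $r_m=mw_{m-1}$, we conclude that on shapes with $m$ leaves
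\begin{equation}\label{comm}
UD=\frac{r_m}{r_{m+1}}\,DU+\Big(1-\frac{r_m}{r_{m+1}}\Big)\mathrm{Id}.
\end{equation}
Let $5\le k<n$. Applying (\ref{comm}) with $m=n-1,n-2,\dots,k$ in turn, we get
\begin{align}
U^{n-k}D&=\frac{r_k}{r_n}DU^{n-k}+\Big(1-\frac{r_k}{r_n}\Big)U^{n-k-1}&&\text{on shapes with $k$ leaves,}\label{up}\\
UD^{n-k}&=\frac{r_k}{r_n}D^{n-k}U+\Big(1-\frac{r_k}{r_n}\Big)D^{n-k-1}&&\text{on shapes with $n-1$ leaves.}\label{down}
\end{align}
Let $G_k=D^{n-k}U^{n-k}$, acting on shapes with $n$ leaves. By (\ref{up}),
\[
G_k\bar P=\frac{r_k}{r_n}G_{k-1}+\Big(1-\frac{r_k}{r_n}\Big)G_k,
\]
and this holds trivially for $k=n$ as well. All rows of $G_5$ and of $G_4$ are equal to $\bpi_n$, so the case $k=5$ says that $\bpi_n$ is stationary. As $G_n$ is the identity, induction on $t$ gives $\bar P^t=\sum_k\p(N_t=k)G_k$.

(b) Multiplying (\ref{down}) with $k=6$ on the left by $D$ gives
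\[
\bar PD^{n-6}=\frac{r_6}{r_n}D^{n-5}U+\Big(1-\frac{r_6}{r_n}\Big)D^{n-6}.
\]
All rows of $D^{n-5}U$ equal $\bpi_6$. The column of the snowflake therefore reads $Ps=\frac{r_6}{r_n}s_*+(1-\frac{r_6}{r_n})s$. The function $s-s_*$ is not identically zero, since $s$ vanishes on combs.

(c) The time $H_j$ that $N$ spends at $j\ge6$ is geometric with parameter $r_j/r_n$. We may take $H_n=1$ and $H_j=\lceil E_j/|\log(1-r_j/r_n)|\rceil$ for $j<n$. Then $H_j\le1+r_nE_j/r_j$, and $H_j/n^2\to E_j/r_j$ for fixed $j$. So for each $k\ge6$, almost surely,
\[
\sum_{j=k}^nH_j\le n+r_n\sum_{j\ge k}\frac{E_j}{r_j}\qquad\text{and}\qquad\frac1{n^2}\sum_{j=k}^nH_j\to\sum_{j\ge k}\frac{E_j}{r_j}.
\]
Now $N_t\ge k$ means that $\sum_{j=k}^nH_j>t$, and $K_c\ge k$ means that $\sum_{j\ge k}E_j/r_j>c$. The last sum has no atoms, and the first two claims follow. Finally, by Markov's inequality,
\[
\p(K_c\ge k)\le e^{-cr_k/2}\prod_{j\ge k}\Big(1-\frac{r_k}{2r_j}\Big)^{-1}\le\exp\Big(-\frac{cr_k}2+\sum_{j\ge k}\frac{r_k}{r_j}\Big),
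\]
and the sum in the exponent is $O(k)$. \qed

\section{Proofs of Theorems \ref{late} and \ref{local}}\label{secrest}

To single out the comb we need to know that no tree contains too many snowflakes.

\begin{lemma}\label{snow}
For every $\xi\in\Xi$ we have $s(\xi)\le5/18$.
\end{lemma}

\begin{proof}
For an internal vertex $v$ of $x\in\C_n$, let $p_v$ be the product of the fractions of leaves in the three branches at $v$. Six leaves span a snowflake exactly when some vertex has two of them in each branch. Comparing with sampling with replacement, we get $s(x)\le90\sum_vp_v^2+O(1/n)$.

Root $x$ at an internal vertex $o$ whose three fractions $m_1,m_2,m_3$ are all at most $\frac12$. For $v\ne o$, let $a$ and $b$ be the fractions in the two branches pointing away from $o$, and let $m=a+b$. Since $ab\le m^2/4$ and $m(1-m)^2\le4/27$,
\[
p_v^2=(ab)^2(1-m)^2\le\frac{abm}{27}=\frac{m^3-a^3-b^3}{81}.
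\]
These bounds telescope, giving $\sum_{v\ne o}p_v^2\le(m_1^3+m_2^3+m_3^3)/81$. Because $m_1+m_2+m_3=1$,
\[
m_1^3+m_2^3+m_3^3=\tfrac14-3p_o-\tfrac34(1-2m_1)(1-2m_2)(1-2m_3)\le\tfrac14-3p_o.
\]
As $p_o\le\frac1{27}$, we obtain $\sum_vp_v^2\le p_o^2-\frac{p_o}{27}+\frac1{324}\le\frac1{324}$. Finally, $\frac{90}{324}=\frac5{18}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{late}]
(a) By (\ref{compare}) and Lemma \ref{shapes}(a),
\[
d_n(t)\le\p(N_t>5)+2n\Big(1-\frac1{2n}\Big)^t.
\]
The transition matrix of $N$ on $\{6,\dots,n\}$ is triangular, with distinct diagonal entries in $[0,1-r_6/r_n]$. For $n\ge61$ we also have $r_6/r_n\le1/(2n)$. So $d_n(t)=O((1-r_6/r_n)^t)$ as $t\to\infty$ with $n$ fixed. Every eigenvalue $\lambda\ne1$ satisfies $|\lambda|^t\le2d_n(t)$, and hence $|\lambda|\le1-r_6/r_n$. Lemma \ref{shapes}(b) shows that this value is attained.

(b) The variable $R=\sum_{j\ge7}E_j/r_j$ satisfies $\E e^{\lambda R}<\infty$ for all $\lambda<r_7$. Thus $\p(K_c\ge7)=O(e^{-\lambda c})$ for such $\lambda$. For $c\ge1$ we have $K_c\le K_1$, and $K_1$ has moments of all orders by Lemma \ref{shapes}(c). H\"older's inequality therefore gives
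\[
\Delta(c):=\sum_{k\ge7}q_k(c)\Big(\binom k6+7\Big)=o(e^{-r_6c}).
\]
By dominated convergence, $e^{r_6c}\,\p(K_c\ge6)=\E\min(e^{r_6c},e^{r_6R})\to\E e^{r_6R}=A$. So $q_6(c)\sim Ae^{-r_6c}$. By (\ref{L}),
\begin{equation}\label{expand}
\Phi_\xi(c)=\tfrac12\E\Big|\sum_{k\ge6}q_k(c)L_k(\xi[k]-\bpi_k)\Big|.
\end{equation}
Since $\frac12\E|L_6(\gamma[6]-\bpi_6)|=\kappa$, it follows that $e^{r_6c}\Phi_\gamma(c)\to A\kappa$. By (\ref{lower}), $\kappa>0$.

Now take any $\xi\in\Xi$, and put $p=s(\xi)$ and $\beta=1-p/s_*$. For $\alpha\le\frac12$ we have $\frac17\le s_*\le\frac15$, and so Lemma \ref{snow} gives
\[
|\beta|\le\max(1-5p,\,7p-1)\le1-p/5.
\]
Write $\xi[k]-\bpi_k=\beta(\gamma[k]-\bpi_k)+\nu_k$. Then $\nu_6=0$. A tree that is not a comb has a vertex with three internal neighbours, and hence contains a snowflake. A union bound over sets of six leaves gives
\[
\|\nu_k\|\le\|\xi[k]-\gamma[k]\|+(1-\beta)\le\Big(\binom k6+7\Big)p.
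\]
Substituting in (\ref{expand}) and using (\ref{L}), we find that
\[
\Phi_\xi(c)\le\Phi_\gamma(c)-p\Big(\tfrac15\Phi_\gamma(c)-\Delta(c)\Big).
\]
The expression in parentheses does not depend on $\xi$, and it is positive for large $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
We first bound the transition densities. Let $z$ be a cladogram on $k\ge4$ of the labels, and let $B$ be the set of the remaining labels. Let $\pi^z$ be the uniform distribution on the cladograms in $\C_n$ that reduce to $z$ when $B$ is deleted. Then $\pi^z\le(2k-5)!!\,\pi_n$. Since all edges now have the same weight, the operators $I_b$ commute, and with $I_B=\prod_{b\in B}I_b$ we have
\[
\pi^z=I_Bz/(w_kw_{k+1}\cdots w_{n-1}).
\]
Moving a leaf of $B$ preserves $\pi^z$. If $k\ge5$ and $a$ is a leaf of $z$, repeated use of (\ref{labcomm}) gives
\[
R_aI_Bz=I_BR_az+\sum_{b\in B}I_{B\setminus\{b\}}z^{a\to b}.
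\]
So moving $a$ turns $\pi^z$ into a mixture that gives weight $w_{k-1}/w_{n-1}$ to $\pi^{z-a}$, and weight $1/w_{n-1}$ to $\pi^{z'}$ for each $z'=z^{a\to b}$. In one step of the chain, the size of $z$ thus drops by one with probability $kw_{k-1}/(nw_{n-1})=r_k/r_n$. A measure $\pi^z$ with four leaves is an average of such measures with five leaves, so we may stop the size at five. Hence $P^u(x,\cdot)$ is a mixture of measures $\pi^z$ in which the size of $z$ has the law of $N_u$, and
\begin{equation}\label{ultra}
P^u(x,y)/\pi_n(y)\le\E\,(2N_u-5)!!\,.
\end{equation}

Let $t=\lfloor cn^2\rfloor$, $u=\lfloor cn^2/3\rfloor$ and $f_x=P^u(x,\cdot)/\pi_n$. By (\ref{ultra}) and Lemma \ref{shapes}(c), the functions $f_x$ are bounded by a constant $M$ that does not depend on $x$ or $n$. The matrix $P$ is symmetric, and $\Pi$ is an orthogonal projection that commutes with it. Since (\ref{sym}) holds at all times, the eigenvalues of $P$ on the range of $\mathrm{Id}-\Pi$ have modulus at most $1-\frac1{2n}$. Therefore
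\[
\frac{|P^t(x,y)-P^t\Pi(x,y)|}{\pi_n(y)}=\big|\langle f_x,P^{t-2u}(\mathrm{Id}-\Pi)f_y\rangle_{\pi_n}\big|\le M^2\Big(1-\frac1{2n}\Big)^{t-2u}\to0,
\]
uniformly in $x$ and $y$. Recall that $\p(S_k=\cdot\mid S_n=\bar y)=y[k]$ when $\alpha=\frac12$. As in the proof of Theorem \ref{main}(a), it follows that
\[
\frac{P^t\Pi(x_n,y_n)}{\pi_n(y_n)}=\frac{\bar P^t(\bar x_n,\bar y_n)}{\bpi_n(\bar y_n)}=\sum_k\p(N_t=k)\sum_\tau\frac{x_n[k](\tau)\,y_n[k](\tau)}{\bpi_k(\tau)}.
\]
The inner sum is at most $(2k-5)!!$. By Lemma \ref{shapes}(c) and dominated convergence, the right side tends to $h_c(\xi,\eta)$. The same bound shows that $h_c$ is continuous on $\Xi\times\Xi$. The two profiles then follow by compactness, as in the proof of Theorem \ref{main}(b).
\end{proof}

\end{document}
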